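\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ve}{\varepsilon}
\newcommand{\pp}{\partial}
\newcommand{\nn}{\nabla}
\newcommand{\OO}{\mathcal O}
\newcommand{\HH}{\mathcal H}
\newcommand{\II}{\mathcal I}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\EE}{\mathcal E}
\newcommand{\GG}{\mathcal G}
\newcommand{\fr}{\mathfrak r}
\newcommand{\fa}{\mathfrak a}
\newcommand{\one}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
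\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Vortex dynamics for exponentially long times]
{Vortex dynamics in Euler flows for exponentially long times}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct smooth solutions of the two-dimensional Euler equation made of $N$
vortices of size $\ve$ which keep their shape, in the uniform norm, up to time
$\exp(c/\ve^2)$, as long as their centers stay away from one another and from the
boundary. The circulations and initial positions are arbitrary, and so are the
Lipschitz, compactly supported, monotone profiles. The gluing construction of
D\'avila, del Pino, Musso and Wei is valid on bounded time intervals, and the longest
time scale previously reached for general configurations was about $\ve^{-1}$. Our
solutions follow a $2N$-dimensional manifold which is invariant up to exponentially
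small errors. We prove that this manifold is stable under rough perturbations, for a
class of profiles that includes vortex patches.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega$ be the plane or a smooth, bounded, simply connected domain in it. The
vorticity $\omega$ and the stream function $\Psi$ of an ideal fluid in $\Omega$ satisfy
\be\label{euler}
\omega_t+\nn^\perp\Psi\cdot\nn\omega=0,\qquad
\Psi(x,t)=\int_\Omega G(x,x')\,\omega(x',t)\,dx' .
\ee
Here $(a_1,a_2)^\perp=(a_2,-a_1)$, and
$$
G(x,x')=\Gamma(x-x')-H(x,x'),\qquad \Gamma(x)=-\frac1{2\pi}\log|x|,
$$
is the Dirichlet Green function of $-\Delta$, with $H=0$ in the plane. We use the
classical bound
\be\label{green}
|\nn_xG(x,x')|\le C_\Omega\,|x-x'|^{-1}.
\ee
For data in $L^1\cap L^\infty$, equation \eqref{euler} has a unique global solution.
It is transported by a continuous flow $\mathsf X_t$ of area-preserving homeomorphisms,
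and it is smooth if the datum is smooth and compactly supported \cite{yudovich,majda}.

\medskip
When $\omega$ concentrates at points $\xi_1,\dots,\xi_N$ with circulations
$\kappa_j\ne0$, these points are expected to move according to the Kirchhoff--Routh
system
\be\label{KR}
\dot\xi_j=V^0_j(\xi):=\kappa_j^{-1}\nn^\perp_{\xi_j}K(\xi),\qquad
K(\xi)=\frac12\sum_{i,j=1}^N\kappa_i\kappa_j\,G_{ij}(\xi_i,\xi_j),
\ee
where $G_{ij}=G$ for $i\ne j$ and $G_{jj}=-H$. Marchioro and Pulvirenti \cite{mp}
justified this law in the weak sense. D\'avila, del Pino, Musso and Wei
\cite[Theorem~1]{ddmw} obtained a description of the cores. Given a collisionless
solution of \eqref{KR} on a fixed interval $[0,T]$, they built smooth solutions
$\omega_0+\phi$, $\Psi_0+\psi$ of \eqref{euler}, where $\omega_0$ is a sum of copies
of the Liouville profile $8(1+|y|^2)^{-2}$ at scale $\ve$. Their remainders satisfy
$|\phi|\le\ve^\sigma\omega_0$ for small $\sigma>0$, and
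$|\psi|+\ve|\nn\psi|\le C\ve^2$.

\medskip
The question studied here is how long such a picture can last. Butt\`a and Marchioro
\cite{bm} proved confinement of the vorticity for times of order $|\log\ve|$, and
conjectured that it holds much longer. For general configurations, the best result we
know is due to Meyer \cite{meyer}: nearly circular vortices stay confined, in balls
whose radius may grow with time, up to times of order
$\ve^{-1}|\log\ve|^{-1/2}$, provided they remain separated. Longer or infinite times
have been reached near special motions. These include certain equilibria
\cite{di,caowang}, motions in which the vortices drift apart \cite{zbarsky,ddmp}, and
periodic motions \cite{hhm,hhr}. We reach the time $\exp(c/\ve^2)$, with pointwise
control of the cores and with no assumption on the motion other than separation.

\medskip
By a \emph{profile} we mean a radial, nonincreasing function $U\ge0$ on $\R^2$ such
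that, for some $M>0$ and $0<\alpha\le1$,
\be\label{profile}
\supp U\subset\bar B_1,\qquad \int_{\R^2}U=1,\qquad U(0)-U(y)\le M|y|^\alpha .
\ee
Jumps are allowed away from the origin, so circular patches are profiles. Given
profiles $U_1,\dots,U_N$, we set
$$
\omega_0(x;\xi)=\sum_{j=1}^N\frac{\kappa_j}{\ve^2}\,U_j\Big(\frac{x-\xi_j}{\ve}\Big),
\qquad \Psi_0(x;\xi)=\int_\Omega G(x,x')\,\omega_0(x';\xi)\,dx',
$$
and for $d>0$ we let
$$
\Xi_d=\{\xi\in\Omega^N:\ |\xi_i-\xi_j|\ge d\ \text{ for } i\ne j,\quad
\dist(\xi_j,\pp\Omega)\ge d\ \text{ for all } j\}.
$$

\begin{theorem}\label{teo1}
Let $U_1,\dots,U_N$ be Lipschitz profiles and $d>0$. There are $c,C,\ve_0>0$ such that
for all $\ve<\ve_0$ and $\xi^0\in\Xi_d$ one can find a smooth solution $(\omega,\Psi)$
of \eqref{euler} and a $C^1$ curve $\xi:[0,T_\ve]\to\Xi_d$, $\xi(0)=\xi^0$, with the
following properties. Either
$$
T_\ve=e^{c/\ve^2}\qquad\text{or}\qquad \xi(T_\ve)\in\pp\Xi_d .
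$$
For $0\le t\le T_\ve$, the vorticity is supported in $\bigcup_jB_{2\ve}(\xi_j(t))$, the
remainders $\phi=\omega-\omega_0(\cdot;\xi(t))$ and $\psi=\Psi-\Psi_0(\cdot;\xi(t))$
satisfy
\be\label{est1}
|\phi|\le C\ve^2\,\|\omega_0\|_{L^\infty},\qquad |\psi|+\ve|\nn\psi|\le C\ve^2
\qquad\text{in }\Omega,
\ee
and
\be\label{est2}
|\dot\xi-V^0(\xi)|+|K(\xi(t))-K(\xi^0)|\le C\ve^4 .
\ee
\end{theorem}

In several situations the second alternative cannot occur.

\begin{corollary}\label{coro}
Fix a configuration $\xi^0$ of distinct points of $\Omega$. If $d$ is small and
$\ve<\ve_0(d)$, then $T_\ve=e^{c/\ve^2}$ in each of the following cases:
\begin{itemize}
\item[(a)] $\Omega=\R^2$ and all the $\kappa_j$ have the same sign;
\item[(b)] for some $\eta>0$, the component of $\xi^0$ in
$\{|K-K(\xi^0)|\le\eta\}$ is a compact set of collisionless configurations. This holds
for every $\xi^0$ when $N=1$ and $\Omega$ is bounded.
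\end{itemize}
\end{corollary}

Theorem \ref{teo1} follows from a stability result that is valid for all profiles.

\begin{theorem}\label{teo2}
Let $U_1,\dots,U_N$ be profiles and $d>0$. There are $c,\sigma,C,\ve_0>0$ and, for each
$\ve<\ve_0$, a family $\omega_*(\cdot;\xi)$ of rearrangements of $\omega_0(\cdot;\xi)$
and a real-analytic vector field $V(\xi)$, defined for $\xi$ near $\Xi_d$, such that
$$
\|\omega_*-\omega_0\|_{L^1}\le C\ve^2,\qquad |V-V^0|\le C\ve^4,
$$
and the following holds. Let $e^{-c/\ve^2}\le\delta\le\ve^{1/\sigma}$, $\xi^0\in\Xi_d$,
and let $\omega$ solve \eqref{euler} with a datum in $L^1\cap L^\infty$ satisfying
$$
\|\omega(\cdot,0)-\omega_*(\cdot;\xi^0)\|_{L^1}
+\|\omega(\cdot,0)-\omega_*(\cdot;\xi^0)\|_{L^3}\le\delta .
$$
Then there is a $C^1$ curve $\xi:[0,T]\to\Xi_d$, $\xi(0)=\xi^0$, with either
$T=\delta^{-\sigma}$ or $\xi(T)\in\pp\Xi_d$, such that for all $t\in[0,T]$:
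\begin{itemize}
\item[(i)] $\|\omega(\cdot,t)-\omega_*(\cdot;\xi(t))\|_{L^1}+|\dot\xi-V(\xi)|\le C\delta^{1/2}$;
\item[(ii)] $|K(\xi(t))-K(\xi^0)|\le C\ve^4$;
\item[(iii)] if one of the distances $|x-\xi_j^0|$ and $|\mathsf X_t(x)-\xi_j(t)|$ is at
most $\frac54\ve$, then they differ by at most $C\ve^3$.
\end{itemize}
\end{theorem}

The choice $\delta=\ve^{k/\sigma}$ gives confinement up to time $\ve^{-k}$, for any
$k\geq 1$, for data prepared to a finite order in $\ve$.

\begin{remark}
Let $\xi^0(t)$, $0\le t\le T$, be a fixed collisionless solution of \eqref{KR}. For
small $d$, \eqref{est2} and Gronwall's inequality give $T_\ve\ge T$ and
$|\xi(t)-\xi^0(t)|\le C\ve^4$. Hence \eqref{est1} holds on $[0,T]$ with $\xi^0(t)$ in
place of $\xi(t)$, which is the form of the result in \cite{ddmw}. On long intervals
the centers must be left free, because \eqref{KR} may have exponentially unstable
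orbits; compare \cite{donati}.
\end{remark}

\begin{remark}
For $d=1$ our constants depend on $\Omega$ only through $C_\Omega$, which is invariant
under dilations. For general $d$ the time in Theorem \ref{teo1} can therefore be taken
as $d^2\exp(cd^2/\ve^2)$ whenever $\ve\le\ve_0d$, with $c$ and $\ve_0$ independent of $d$.
\end{remark}

\begin{remark}
We point out what is not proved. First, the data must be close to $\omega_*$. Exactly
radial vortices are in general not close enough, so Theorem \ref{teo2} does not contain
the result of \cite{meyer}, which allows a larger class of data. Second,
$\exp(c/\ve^2)$ is the usual limit of analytic averaging with fast frequency
$\ve^{-2}$, but we do not prove that it is optimal. Third, the Liouville profile is not
compactly supported, and for it we obtain no rate. One can apply Theorem \ref{teo1} to
its normalized truncation at radius $R$ and let $R\to\infty$ slowly as $\ve\to0$. This
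gives $\ve^2\|\phi\|_{L^\infty}+\|\phi\|_{L^1}\to0$ up to any prescribed time of the
form $\exp(o(\ve^{-2}))$, as long as the centers stay in $\Xi_d$.
\end{remark}

Several ideas in the proof come from earlier work. The general plan, a very accurate
approximation corrected with the help of a coercive quadratic form and a modulation of
the centers, is that of \cite{ddmw}; see also \cite{gallay} for viscous vortices.
Exponential accuracy is obtained with Neishtadt's iteration \cite{neishtadt}, which was
used for Hamiltonian slow manifolds in \cite{gl,mackay}. The quadratic form is
Arnold's, see \cite{gs}. Our functional $\PP$ is a deformation of the angular momentum
used in \cite{wp}, and the use of approximate streamlines in place of circles appears
in \cite{meyer}. That adiabatic invariants can stabilize slow manifolds is known in
finite dimensions \cite{bh}, and exponential adiabatic theorems under a gap condition
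are known in quantum mechanics \cite{nenciu}. The version we need, Lemma \ref{adia},
allows continuous spectrum and a forcing term that loses a derivative. We prove it
directly.

\medskip
Section \ref{scheme} outlines the argument, and the remaining sections give the details.

\section{Scheme of the proof}\label{scheme}

\subsection{The approximate solution}
In the variable $y=(x-\xi_j)/\ve$, we regard the $j$-th vortex as a superposition of
nested patches. Their boundaries turn with frequency $\ve^{-2}$, while $\xi$ moves with
speed of order one. We look for boundaries that depend on time only through $\xi$. One
step of the natural iteration gains a factor $\ve^2$ and loses one derivative in $\xi$.
Since everything is analytic in $\xi$, about $\ve^{-2}$ steps are possible, and the
final error is $e^{-c/\ve^2}$.

\subsection{The true solution}
An energy estimate for the remainder allows exponential growth in time, and so cannot
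take us beyond a power of $\ve^{-1}$. We use two norms instead. Let
$\beta(r,\theta,t)$ be the area per unit angle between the true and the approximate
patch with label $r$. After a suitable choice of $\xi(t)$, it solves
$$
\ve^2\pp_t\Sigma\beta=\tilde A(\xi(t))\beta+F .
$$
Here $\Sigma$ is a multiple of $\pp_\theta^{-1}$ on each vortex, $\tilde A$ is positive
whatever the signs of the $\kappa_j$, and $F$ is superlinearly small. The total action
of this linear system is conserved up to exponentially small errors, and it controls
the weak norm $\|\Sigma\beta\|$. The strong norm $\|\beta\|$ is controlled by a
functional $\PP$. The derivative of $\PP$ is, at main order, a compact quadratic form,
which can be bounded through the weak norm. All losses in this loop are polynomial in
$\ve^{-1}$ and $t$.

\subsection{Notation}
After a dilation and a change of the constants we may assume $d=1$. Throughout, $\ve$ is
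small, and $C$ depends only on $N$, the $\kappa_j$, $M$, $\alpha$ and $C_\Omega$. We let
$$
\OO_\ell=\{\xi\in\C^{2N}:\dist(\xi,\Xi_1)<\ell\},\qquad \pp_V=V\cdot\nn_\xi .
$$
The small constant $\ell>0$ will be decreased finitely many times. For $\xi\in\Xi_1$,
the function $G_{ji}$ is harmonic in each variable on
$B_{1/4}(\xi_j)\times B_{1/4}(\xi_i)$. Its gradient there is bounded by $C$, by
\eqref{green} and, when $i=j$, the maximum principle. Hence it extends holomorphically,
with bounded derivatives, to a complex neighborhood of $(\xi_j,\xi_i)$ of fixed size.
Scalar products and transposes are extended bilinearly to complex vectors. We use the
standard fact that a bounded map into a H\"older space is holomorphic if its pointwise
evaluations are.

Each profile can be written, almost everywhere, as $U=\int\one_{B_r}\,d\nu(r)$ with
$\nu$ a positive measure on $(0,1]$. By \eqref{profile},
\be\label{nu}
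\nu((0,1])\le M,\qquad \nu((0,r))\le Mr^\alpha,\qquad \int r^2\,d\nu=\frac1\pi .
\ee
With $r_<=\min(r,s)$ and $r_>=\max(r,s)$, the angular velocity induced by $U$ is
$$
\Lambda(r)=\frac12\int\frac{s^2}{r_>^2}\,d\nu(s),\qquad
\frac1{8\pi}\le\Lambda\le\frac M2\quad\text{on }(0,2].
$$
We also recall the expansion
\be\label{fourier}
\Gamma(re^{i\theta}-se^{i\theta'})=-\frac{\log r_>}{2\pi}
+\sum_{n\ne0}\frac1{4\pi|n|}\Big(\frac{r_<}{r_>}\Big)^{|n|}e^{in(\theta-\theta')} .
\ee
We write $z=re^{i\theta}$ for labels and $y=\rho e^{i\theta}$ for positions, and
$|\theta-\theta'|$ is the distance on the circle. For $k=0,\frac12,1,\frac32$ and $f$
defined on a punctured disc, $|f|_k$ is the $C^k$ norm of $f$ \emph{in the variables}
$(\log r,\theta)$, where $C^{3/2}=C^{1,1/2}$. The operator $\Pi$ subtracts the mean in
$\theta$, and $\pp_\theta^{-1}$ is the primitive with zero mean. Finally, $X$ is the
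space of functions $h$ on $\bar B_2\setminus\{0\}$ with $|h|_{3/2}<\infty$ and $\Pi h=h$.

\section{Construction of the approximate solution}\label{approx}

For small $h\in X$ we set
$$
\Phi_h(z)=z\sqrt{1+h(z)},\qquad \II_h=\frac{r^2}2(1+h),\qquad
J_h=\det D\Phi_h=1+h+\frac r2\,\pp_rh .
$$
The map $\Phi_h-\mathrm{id}$ has Lipschitz constant at most $C|h|_1$. When $h$ is real,
$\Phi_h(B_r)$ is the region $\rho^2/2<\II_h(r,\theta)$, and its area is $\pi r^2$.

Given $\xi$, $V$ and real $h=(h_1,\dots,h_N)$, we write $\Phi_j,\II_j,J_j$ for the
objects associated with $h_j$, and define
\begin{gather*}
\bar D_{j,r}=\Phi_j(B_r),\qquad \bar W_j=\int\one_{\bar D_{j,r}}\,d\nu_j(r),\qquad
\omega_*=\sum_j\frac{\kappa_j}{\ve^2}\,\bar W_j\Big(\frac{x-\xi_j}\ve\Big),\\
\varphi_j(x)=\sum_i\kappa_i\int G_{ji}\big(x,\xi_i+\ve\Phi_i(z')\big)\,U_i(z')J_i(z')\,dz',\\
\bar\Psi_j(y)=\kappa_j\,\Gamma*\bar W_j(y)+\varphi_j(\xi_j+\ve y)+\ve V_j^\perp\cdot y,
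\qquad \Theta_j=-\rho^{-1}\pp_\rho\bar\Psi_j .
\end{gather*}
Thus $\bar\Psi_j$ is the stream function of $\omega_*$ in a frame moving with velocity
$V_j$. In that frame, the curves $\pp\bar D_{j,r}$ are transported exactly when
$\ve^2\pp_t\II_j=\pp_\theta(\bar\Psi_j\circ\Phi_j)$. We denote the energy by
$\EE(\omega)=\frac12\iint G\,\omega\,\omega$.

\begin{prop}\label{prop}
There are $\ell,c_0>0$ and holomorphic maps $h:\OO_\ell\to X^N$ and
$V:\OO_\ell\to\C^{2N}$, real at real points, with $|h_j|_{3/2}\le C\ve^2$ and
$|V|\le C$, such that for real $\xi\in\OO_\ell$:
\begin{itemize}
\item[(a)] $\ve^2\pp_\theta^{-1}\pp_V\II_j=\Pi[\bar\Psi_j\circ\Phi_j]+R_j$, where
$|R_j/r^2|_{3/2}\le e^{-c_0/\ve^2}$;
\item[(b)] $|\Theta_j\circ\Phi_j-\kappa_j\Lambda_j|_{1/2}\le C\ve^2$, and
$\Theta_j\circ\Phi_j$ extends holomorphically to $\OO_\ell$ with the same bound;
\item[(c)] $|V-V^0|+|\EE(\omega_*)-K(\xi)-\EE_\ve|\le C\ve^4$, with $\EE_\ve$
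independent of $\xi$.
\end{itemize}
\end{prop}

\subsection{The self-induced field}
We drop the index $j$. The formula $\Gamma(w)=-\frac1{4\pi}\log(w\cdot w)$ makes sense
for $w=\Phi_h(z)-\Phi_h(z')$ with $h$ complex and $|h|_1$ small, and then
$|\nn^k\Gamma(w)|\le C|z-z'|^{-k}$ for $k=1,2$. With $\Phi=\Phi_h$ and $J=J_h$, define
\begin{gather*}
E_h(z)=\int\nn\Gamma(\Phi(z)-\Phi(z'))\,UJ\,dz',\qquad e_h(z)=\frac{E_h(z)-E_h(0)}{r},\\
f_h(z)=\int\big[\Gamma(\Phi(z)-\Phi(z'))-\Gamma(-\Phi(z'))\big]\,UJ\,dz'-E_h(0)\cdot\Phi(z).
\end{gather*}
For real $h$, the function $f_h$ is $\Gamma*\bar W$ minus its affine part at the origin,
composed with $\Phi$. We have $E_0(z)=-\Lambda(r)z$, and differentiation under the
integral gives
\be\label{gradf}
\nn f_h=r\,(D\Phi_h)^Te_h,\qquad f_h(0)=0 .
\ee

\begin{lemma}\label{field}
The map $h\mapsto(E_h(0),e_h)\in\C^2\times C^{1/2}$ is bounded and holomorphic on a
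fixed ball around $0$ in $C^1$. The map $h\mapsto f_h/r^2\in C^{3/2}$ is bounded and
holomorphic on a fixed ball around $0$ in $X$.
\end{lemma}

\begin{proof}
Write $E_h=\int E^s\,d\nu(s)$, where $E^s$ is defined with $\one_{B_s}$ in place of
$U$. Clearly $|E^s|\le Cs$. The values of the kernel at $z$ and $\tilde z$ differ by at
most $C|z-\tilde z|^{1/2}(|z-z'|^{-3/2}+|\tilde z-z'|^{-3/2})$, so that
$$
|E^s(z)-E^s(\tilde z)|\le C|z-\tilde z|^{1/2}s^{1/2}.
$$
For $|z|\le s/2$ we also have
$$
E^s(z)=-\int_0^{2\pi}\Gamma\big(\Phi(z)-\Phi(se^{i\theta'})\big)\,
\big(\pp_{\theta'}\Phi(se^{i\theta'})\big)^\perp d\theta' .
$$
This is the divergence theorem for real $h$, and it follows for complex $h$ by analytic
continuation. It shows that $E^s$ has Lipschitz constant at most $C$ on $B_{s/2}$. We
use the first bound when $s\le2\max(|z|,|\tilde z|)$ and the second one otherwise, and
find
$$
|E_h(z)-E_h(\tilde z)|\le C|z-\tilde z|^{1/2}\max(|z|,|\tilde z|)^{1/2}.
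$$
Hence $|e_h|_{1/2}\le C$. By \eqref{gradf}, $|f_h|\le Cr^2$ and
$r\nn(f_h/r^2)=(D\Phi_h)^Te_h-2(f_h/r^2)\,z/r$, which gives $|f_h/r^2|_{3/2}\le C$. All
pointwise values are holomorphic in $h$.
\end{proof}

\subsection{The linearized operator}
Let a dot denote the derivative at $0$ in the direction $h\in X$, and set
$Lh=-2\Pi[\dot f/r^2]$. By Lemma \ref{field}, $L$ is bounded on $X$.

\begin{lemma}\label{L}
The operator $L$ is an isomorphism of $X$, with $\|L^{-1}\|\le C$, and it preserves each
Fourier mode in $\theta$.
\end{lemma}

\begin{proof}
The first variation of $\bar W$ is the measure
$\frac{s^2}2h(s,\theta')\,d\theta'd\nu(s)$, and $\dot\Phi=zh/2$. By \eqref{fourier}, the
Fourier coefficients of $Lh$ are
$$
(Lh)_n(r)=\Lambda(r)h_n(r)-\frac1{2|n|}\int\frac{s^2}{r^2}
\Big[\Big(\frac{r_<}{r_>}\Big)^{|n|}-\one_{|n|=1}\frac rs\Big]h_n(s)\,d\nu(s).
$$
For $0\le\tau\le1$ let $L_\tau=1-\tau+\tau L$ and
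$\Lambda_\tau=1-\tau+\tau\Lambda\ge\frac1{8\pi}$. If $|n|\ge2$, then
$s^2r^{-2}(r_</r_>)^{|n|}\le s^2/r_>^2$, so the second term above is at most
$\frac12\Lambda(r)\sup|h_n|$ in modulus. If $|n|=1$, then
$$
(L_\tau h)_n(r)=\Lambda_\tau(r)h_n(r)
+\tau\int_{(0,r)}\frac s{2r}\Big(1-\frac{s^2}{r^2}\Big)h_n(s)\,d\nu(s),
$$
and Gronwall's inequality for the finite measure $\nu$ applies. In both cases
$$
\sup|h_n|\le C\sup|(L_\tau h)_n|\le C|n|^{-3/2}|L_\tau h|_{3/2}.
$$
Summing over $n\ne0$, we get $|h|_0\le C|L_\tau h|_{3/2}$.

Next, \eqref{gradf} gives $\nn\dot f=r\dot e-\frac12\Lambda\,(hz+r^2\nn h)$, while
$|\dot e|_{1/2}\le C|h|_1$ by Lemma \ref{field} and Cauchy's inequality. It follows that
$|\dot f/r^2|_1\le C|h|_1$ and that, with $\tilde\nn=(r\pp_r,\pp_\theta)$,
$$
|\tilde\nn L_\tau h-\Lambda_\tau\tilde\nn h|_{1/2}\le C|h|_1 .
$$
Since $\Lambda$ is Lipschitz in $\log r$, we obtain
$|h|_{3/2}\le C|L_\tau h|_{3/2}+C|h|_1$. Interpolating $|h|_1$ between $|h|_0$ and
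$|h|_{3/2}$ yields $|h|_{3/2}\le C|L_\tau h|_{3/2}$, uniformly in $\tau$. As $L_0$ is the
identity, the method of continuity concludes the proof.
\end{proof}

\subsection{An iteration lemma}
The next lemma is a form of Neishtadt's argument \cite{neishtadt}. It will be used twice.

\begin{lemma}\label{iter}
Let $\mathcal Y$ be the complexification of a real Banach space and $\mathcal B$ a real
bounded operator on it. Let $\QQ$ and $\mathcal V$ be holomorphic on
$\OO_\ell\times\{\|u\|<\ve\}$, with values in $\mathcal Y$ and $\C^{2N}$, and real at
real points. Assume $\|\QQ\|\le C_0\ve^2$ and $|\mathcal V|+\|\mathcal B\|\le C_0$. Then
for small $\ve$ there is a holomorphic $u:\OO_{\ell/2}\to\mathcal Y$, real at real
points, with $\|u\|\le2C_0\ve^2$ and
$$
\|u-\QQ(\xi,u)-\ve^2\mathcal B\,\pp_{\mathcal V(\xi,u)}u\|\le e^{-c/\ve^2},
\qquad c=c(C_0,\ell,N)>0 .
$$
\end{lemma}

\begin{proof}
Let $u^0=0$ and
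$u^{n+1}=\QQ(\xi,u^n)+\ve^2\mathcal B\,\pp_{\mathcal V(\xi,u^n)}u^n$. Let $\|\cdot\|_n$
be the supremum over $\OO_{\ell-nb\ve^2}$, where $b$ is a large constant. On
$\|u\|\le\ve/2$, Cauchy's inequality bounds the Lipschitz constants of $\QQ$ and
$\mathcal V$ in $u$ by $C\ve$ and $C\ve^{-1}$. It also gives
$\|\nn_\xi u\|_{n+1}\le C(b\ve^2)^{-1}\|u\|_n$. Hence, as long as $\|u^n\|_n$ and
$\|u^{n-1}\|_n$ are at most $2C_0\ve^2$,
$$
\|u^{n+1}-u^n\|_{n+1}\le C(\ve+b^{-1})\|u^n-u^{n-1}\|_n\le\tfrac12\|u^n-u^{n-1}\|_n .
$$
By induction, $\|u^{n+1}-u^n\|_{n+1}\le2^{-n}C_0\ve^2$. We take $u=u^n$ for the largest
$n$ with $(n+1)b\ve^2\le\ell/2$.
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop}}
We choose $V_j$ so that $\nn\bar\Psi_j(0)=0$, that is,
$$
V_j=\mathcal V_j(\xi,h):=\ve^{-1}\kappa_jE_{h_j}(0)^\perp+\nn^\perp\varphi_j(\xi_j).
$$
Then $\bar\Psi_j\circ\Phi_j=\bar\Psi_j(0)+\kappa_jf_{h_j}+q_j$, where
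$$
q_j=\varphi_j(\xi_j+\ve\Phi_j)-\varphi_j(\xi_j)-\ve\nn\varphi_j(\xi_j)\cdot\Phi_j
=\ve^2\int_0^1(1-\tau)D^2\varphi_j(\xi_j+\tau\ve\Phi_j)[\Phi_j,\Phi_j]\,d\tau .
$$
For $\xi\in\OO_\ell$ and $h$ in a fixed ball, $q_j/r^2$ is holomorphic and of size
$O(\ve^2)$ in $C^{3/2}$. After division by $r^2/2$, the equation in (a) with $R_j=0$
becomes
\be\label{fixed}
\kappa_jL_jh_j=\kappa_j\big(2\Pi[f_{h_j}/r^2]+L_jh_j\big)+2\Pi[q_j/r^2]
-\ve^2\pp_\theta^{-1}\pp_{\mathcal V}h_j .
\ee
Since $f_0$ is radial, the first term on the right is $O(|h|_{3/2}^2)$. Since
$E_0(0)=0$, we have $|\mathcal V|\le C$ for $|h|_{3/2}<\ve$. Lemmas \ref{L} and
\ref{iter} now provide $h$ and $V=\mathcal V(\xi,h(\xi))$ satisfying (a). Part (b)
follows from Lemma \ref{field} and the identities
\begin{align*}
\Theta_j\circ\Phi_j&=-r^{-2}(1+h_j)^{-1/2}\,z\cdot(\nn\bar\Psi_j)\circ\Phi_j,\\
(\nn\bar\Psi_j)\circ\Phi_j&=\kappa_jr\,e_{h_j}
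+\ve\big[\nn\varphi_j(\xi_j+\ve\Phi_j)-\nn\varphi_j(\xi_j)\big].
\end{align*}

We turn to (c). After decreasing $\ell$ we have $|\nn_\xi h|_{3/2}\le C\ve^2$. Hence the
right side of \eqref{fixed} equals $2\Pi[q_j/r^2]\big|_{h=0}+O(\ve^4)$. At $h=0$, the
function $q_j$ is harmonic in $z$ and vanishes to second order, so it has no modes
$\pm1$. By Lemma \ref{L}, the modes $\pm1$ of $h_j$ are $O(\ve^4)$. Therefore the first
moment
$$
\mathbf c_j(\xi)=\int y\,\bar W_j\,dy
=\iint\frac{r^3}3(1+h_j)^{3/2}(\cos\theta,\sin\theta)\,d\theta\,d\nu_j
$$
is $O(\ve^4)$ on $\OO_\ell$, and so is $\nn_\xi\mathbf c_j$ on a smaller set. Moreover
$\bar W_j-U_j$ has integral zero and $L^1$ norm $O(\ve^2)$. The mean value property and
Taylor's formula then give
\be\label{multi}
\Big|\int\varphi(\xi_j+\ve y)\bar W_j\,dy-\varphi(\xi_j)\Big|\le C\ve^4\sup|\nn\varphi|
\ee
for every $\varphi$ harmonic in $B_{1/8}(\xi_j)$.

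Now differentiate (a) in $\theta$, multiply by $\Phi_j$, and integrate with respect to
$d\theta\,d\nu_j$. By the divergence theorem and the oddness of $\nn\Gamma$,
$$
\ve^2\pp_V\mathbf c_j+O(e^{-c_0/\ve^2})=\int\bar W_j\nn^\perp\bar\Psi_j\,dy
=\ve\Big(\int\bar W_j\,\nn^\perp\varphi_j(\xi_j+\ve y)\,dy-V_j\Big).
$$
Applying \eqref{multi} in both variables of $G_{ji}$, we get $V=V^0+O(\ve^4)$. In the
same way,
$$
\EE(\omega_*)=K(\xi)+O(\ve^4)+\frac12\sum_j\kappa_j^2
\Big(\iint\Gamma(y-y')\bar W_j(y)\bar W_j(y')\,dy\,dy'-\frac{\log\ve}{2\pi}\Big).
$$
Written in the variables $z,z'$, the double integral is a bounded holomorphic function of
$h_j$. Its derivative at $0$ vanishes, because $\Gamma*U_j$ is radial and $\Pi h_j=h_j$.
So it is constant up to $O(\ve^4)$. \qed

\section{The equation for the remainder}\label{setup}

Let $\omega$ be as in Theorem \ref{teo2}. We take $c\le c_0$, so that
$|R_j/r^2|_{3/2}\le\delta$. Let $\hat\omega=\omega_*(\cdot;\xi^0)\circ\mathsf X_t^{-1}$,
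and let $\hat\Psi$ be its stream function. The $L^p$ norms of $\omega-\hat\omega$ are
conserved. By \eqref{green}, the function $\Psi^e=\Psi-\hat\Psi$ satisfies
\be\label{ext}
|\nn\Psi^e|\le C\delta\qquad\text{for all times.}
\ee
For real $\xi\in\OO_\ell$ and $0<r\le1$ we define
\begin{gather*}
D_{j,r}(t,\xi)=\ve^{-1}\big(\mathsf X_t(\xi_j^0+\ve\bar D_{j,r}(\xi^0))-\xi_j\big),\qquad
\chi_{j,r}=\one_{D_{j,r}}-\one_{\bar D_{j,r}(\xi)},\\
W_j'=\int\chi_{j,r}\,d\nu_j(r),\qquad
\beta_j(r,\theta)=\int_0^\infty\chi_{j,r}\,\rho\,d\rho,\qquad
b_j(r,\theta)=\int_0^\infty|\chi_{j,r}|\,\rho\,d\rho .
\end{gather*}
Thus $\hat\omega-\omega_*=\sum_j\kappa_j\ve^{-2}W_j'((x-\xi_j)/\ve)$. No regularity of
$\pp D_{j,r}$ will be used. We write $\la\cdot,\cdot\ra$ and $\|\cdot\|$ for the scalar
product and the norm of $\bigoplus_jL^2(d\nu_j\,d\theta)$, and $\HH$ for the subspace of
functions with zero mean in $\theta$. Since $|D_{j,r}|=|\bar D_{j,r}|$, we have
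$\beta\in\HH$. The sets $D_{j,r}$ are locally uniformly bounded and vary continuously in
measure, so $\beta$ is a continuous function of $(t,\xi)$ with values in $\HH$.

\medskip
Let $\xi(t)$ be a $C^1$ curve in $\Xi_1$ with $\dot\xi=V(\xi)+v$, along which
$D_{j,1}\subset\bar B_{3/2}$. In the $j$-th moving frame, particles obey
$\ve^2\dot y=\nn^\perp\Psi_j$, where $\Psi_j=\bar\Psi_j+\tilde\psi_j$ and
\begin{gather*}
\tilde\psi_j=\psi_j'+\ve v_j^\perp\cdot y+\psi_j^e,\qquad
\psi_j^e(y)=\Psi^e(\xi_j+\ve y)-\Psi^e(\xi_j),\\
\psi_j'(y)=\sum_i\kappa_i\int\Gamma_{ji}(y,y')W_i'(y')\,dy',\\
\Gamma_{ji}(y,y')=\delta_{ij}\Gamma(y-y')+G_{ji}(\xi_j+\ve y,\xi_i+\ve y')-G_{ji}(\xi_j,\xi_i).
\end{gather*}
We test the transport equation for $\one_{D_{j,r}}$ against functions of $\theta$. This
is legitimate because the velocity is bounded and $\rho^{-1}$ is locally integrable. In
the sense of distributions we obtain
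$$
\ve^2\pp_t\int_0^\infty\one_{D_{j,r}}\,\rho\,d\rho
=\pp_\theta\int_0^\infty\one_{D_{j,r}}\,\pp_\rho\Psi_j\,d\rho .
$$
Subtracting the identity in Proposition \ref{prop}(a) gives
\be\label{exact}
\ve^2\pp_t\pp_\theta^{-1}\beta_j
=\Pi\Big[\int_0^\infty\chi_{j,r}\,\pp_\rho\Psi_j\,d\rho+\tilde\psi_j\circ\Phi_j\Big]
-R_j-\ve^2\pp_\theta^{-1}\pp_v\II_j .
\ee
To isolate the linear part, we define $\Sigma,A(\xi):\HH\to\HH$ and $Z:\R^{2N}\to\HH$ by
\begin{gather*}
(\Sigma\beta)_j=-\kappa_j\pp_\theta^{-1}\beta_j,\qquad
(A\beta)_j=\kappa_j\Pi\Big[(\Theta_j\circ\Phi_j)\beta_j-\sum_i\kappa_i\GG_{ji}\beta_i\Big],
\qquad (Zv)_j=v_j\cdot z,\\
\GG_{ji}\beta_i(z)=\iint\Gamma_{ji}\big(\Phi_j(z),\Phi_i(se^{i\theta'})\big)\,
\beta_i(s,\theta')\,d\theta'd\nu_i(s).
\end{gather*}
The operator $\Sigma$ is skew-adjoint and $A$ is symmetric. Since
$v_j^\perp\cdot z=-\pp_\theta^{-1}(v_j\cdot z)$, multiplication of \eqref{exact} by
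$-\kappa_j$ yields
\be\label{eqbeta}
\ve^2\pp_t\Sigma\beta=A(\xi)\beta-\ve\Sigma Zv+F^1+F^2 .
\ee
Here
$$
F_j^2=-\ve\kappa_j\Pi[v_j^\perp\cdot(\Phi_j-z)]+\ve^2\kappa_j\pp_\theta^{-1}\pp_v\II_j,
\qquad \|F^2\|\le C\ve^3|v|,
$$
and
$F_j^1=\kappa_jR_j-\kappa_j\Pi[\mathcal T_1+\mathcal T_2+\mathcal T_3+\psi_j^e\circ\Phi_j]$,
with
\be\label{terms}
\begin{gathered}
\mathcal T_1=(\Theta_j\circ\Phi_j)\beta_j-\int_0^\infty\chi_{j,r}\Theta_j\,\rho\,d\rho,\qquad
\mathcal T_2=\int_0^\infty\chi_{j,r}\,\pp_\rho\tilde\psi_j\,d\rho,\\
\mathcal T_3=\psi_j'\circ\Phi_j-\sum_i\kappa_i\GG_{ji}\beta_i .
\end{gathered}
\ee

\section{Linear estimates}

\subsection{The quadratic form}
Let
$$
(A_0\beta)_j=\kappa_j^2\,\Pi\Big[\Lambda_j\beta_j
-\iint\Gamma(z-se^{i\theta'})\beta_j(s,\theta')\,d\theta'd\nu_j(s)\Big].
$$

\begin{lemma}\label{coer}
The operator $A_0$ is bounded and self-adjoint, $A_0Z=0$, and
$\la A_0\beta,\beta\ra\ge C^{-1}\|\beta\|^2$ if $Z^*\beta=0$. The map $A(\xi)$ extends
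holomorphically to $\OO_\ell$, with $\|A(\xi)-A_0\|\le C\ve^2$.
\end{lemma}

\begin{proof}
By \eqref{fourier}, $A_0$ preserves Fourier modes. On the mode $n$ of one vortex, its
form is a fixed positive multiple of
$$
Q_n(u)=\int\Lambda|u|^2d\nu
-\iint\frac1{2|n|}\Big(\frac{r_<}{r_>}\Big)^{|n|}u(r)\overline{u(s)}\,d\nu\,d\nu .
$$
For $|n|=1$, expanding the square shows that
$$
Q_n(u)=\frac14\iint\frac{|s\,u(r)-r\,u(s)|^2}{r_>^2}\,d\nu\,d\nu .
$$
This vanishes for $u=r$. If $\int ru\,d\nu=0$, it is at least
$\frac1{2\pi}\int|u|^2d\nu$, by \eqref{nu} and because $r_>\le1$. For $|n|\ge2$ the
kernel is at most half of the kernel for $n=1$. Since $Q_1(|u|)\ge0$, we get
$Q_n(u)\ge\frac12\int\Lambda|u|^2d\nu$. The same comparison gives
$Q_n(u)\le2\int\Lambda|u|^2d\nu$ for all $n\neq0$.

The kernel $\Gamma(\Phi_j(z)-\Phi_j(z'))-\Gamma(z-z')$ is holomorphic in $\xi$ and
uniformly $O(\ve^2)$. The kernel $G_{ji}(\xi_j+\ve\Phi_j(z),\xi_i+\ve\Phi_i(z'))$ is, up
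to $O(\ve^2)$, the sum of a function of $z$ and a function of $z'$. These two do not
contribute to $A$, because of $\Pi$ and because $\beta$ has zero mean. Together with
Proposition \ref{prop}(b), this proves the last assertion.
\end{proof}

\subsection{The slow directions}
The operator $\Sigma$ maps the range of $Z$ bijectively onto itself. Hence the matrix
$\mathsf S=Z^*\Sigma Z$ is invertible. We now deform the range of $Z$ into an almost
invariant family of subspaces.

\begin{lemma}\label{slow}
After decreasing $\ell$ and $c_0$, there are holomorphic families, real at real points,
of linear maps $Y(\xi):\C^{2N}\to\HH\otimes\C$ and matrices $\mathsf M(\xi)$,
$\xi\in\OO_\ell$, such that $\|Y-Z\|+|\mathsf M|\le C\ve^2$ and
\be\label{eqY}
\|AY-\ve^2\Sigma\,\pp_VY-\Sigma Y\mathsf M\|\le e^{-c_0/\ve^2}.
\ee
The operator $\tilde A=A+(\Sigma Y)(\Sigma Y)^*$ satisfies
$\|\tilde A\|+\|\tilde A^{-1}\|\le C$ on $\OO_\ell$. For real $\xi$ it is self-adjoint
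and $\tilde A\ge C^{-1}$.
\end{lemma}

\begin{proof}
Let $Y=Z+Y'$ with $Z^*Y'=0$. We want to solve approximately
$$
A_0Y'-\Sigma Z\mathsf M=-(A-A_0)(Z+Y')+\Sigma Y'\mathsf M+\ve^2\Sigma\,\pp_VY' .
$$
By Lemma \ref{coer}, the left side is an isomorphism from the space of pairs
$(Y',\mathsf M)$ onto $\HH^{2N}$. The first two terms on the right are $O(\ve^2)$ when
$\|Y'\|+|\mathsf M|<\ve$. So Lemma \ref{iter} applies. Finally, $\tilde A$ is within
$C\ve^2$ of $A_0+(\Sigma Z)(\Sigma Z)^*$, which is positive definite by Lemma \ref{coer}.
\end{proof}

\subsection{An adiabatic estimate}
The next lemma is what removes the exponential growth in time. The forcing $F$ need not
lie in the range of $\Sigma$.

\begin{lemma}\label{adia}
Let $C_0\ge1$. There are $c_1,C>0$, depending only on $C_0$, such that the following
holds for small $\ve$ and $e^{-c_1/\ve^2}\le\mu\le1$. Let $\Sigma$ be skew-adjoint on a
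real separable Hilbert space $\HH$, with $\|\Sigma\|\le C_0$. Let $A(t)$,
$0\le t\le T$, be a $C^1$ family of self-adjoint operators with
$C_0^{-1}\le A\le C_0$ and $\|\dot A\|\le C_0$. Assume that for each $t$ there is a
holomorphic family $A^t(s)$, $|s|<1/C_0$, self-adjoint for real $s$, with
$$
A^t(0)=A(t),\qquad \|A^t(s)\|+\|A^t(s)^{-1}\|\le C_0,
$$
and $\|A^t(s)-A(t+s)\|\le\mu$ whenever $t+s\in[0,T]$. If $\beta\in C([0,T];\HH)$ satisfies
$$
\ve^2\pp_t\Sigma\beta=A(t)\beta+F,\qquad \beta(0)=0,\qquad \|\beta\|\le1,\qquad \|F\|\le\mu,
$$
then
$$
\sup_{[0,T]}\|\Sigma\beta\|^2\le C\ve^{-4}(1+T)\,\mu^{1/2}.
$$
\end{lemma}

\begin{proof}
Set $\zeta=\Sigma\beta$, $B=A^{-1}$, $a=1/(4C_0^4)$ and $g(s)=e^{-s^2/\ve^2}$. We may
assume $\mu<a$. The function $\zeta$ is Lipschitz with constant $C\ve^{-2}$, and
\be\label{Bzeta}
\ve^2B\dot\zeta=\beta+BF,\qquad \la\beta,\zeta\ra=0 .
\ee

\emph{Step 1: short times.} By \eqref{Bzeta},
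$\frac d{dt}\la B\zeta,\zeta\ra=\la\dot B\zeta,\zeta\ra+2\ve^{-2}\la BF,\zeta\ra$. Hence
\be\label{short}
\|\zeta(t')\|\le C\|\zeta(t)\|+C\ve^{-2}\mu\qquad\text{for }|t-t'|\le2a .
\ee
This settles the case $T\le2a$. From now on $T>2a$ and $t\in[a,T-a]$.

\smallskip
\emph{Step 2: absence of low frequencies.} We claim that if $f$ is holomorphic on
$|s|\le2a$ with $\|f\|\le1$, then
\be\label{low}
\Big|\int_{-a}^ag(s)\la\beta(t+s),f(s)\ra\,ds\Big|\le C\mu .
\ee
Let $f_0=gf$ and $f_{n+1}=\ve^2\Sigma\,\pp_s\big(A^t(s)^{-1}f_n\big)$, and put
$I_n=\int_{-a}^a\la\beta(t+s),f_n(s)\ra\,ds$. We have
$A^t(s)\beta(t+s)=\ve^2\dot\zeta(t+s)+O(\mu)$, so an integration by parts gives
$$
|I_n-I_{n+1}|\le C\big(\|f_n(a)\|+\|f_n(-a)\|\big)+C\mu\sup_{[-a,a]}\|f_n\| .
$$
Let $\varrho=eC_0^2\ve^2$ and $n\le n_*=\lfloor a/(4\varrho)\rfloor$. Cauchy's inequality,
applied $n$ times on discs of radius $\varrho$, gives
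$$
\|f_n(s)\|\le e^{-n}\sup_{|s'-s|\le n\varrho}|g(s')|\qquad\text{for }s\in[-a,a].
$$
The supremum is at most $e^{(n\varrho/\ve)^2}\le e^{n/2}$. For $s=\pm a$ it is at most
$e^{-a^2/(2\ve^2)}$. Summing over $n<n_*$, we obtain
$|I_0|\le C(e^{-n_*/2}+e^{-a^2/(2\ve^2)}+\mu)$. This proves \eqref{low} if $c_1$ is small.

\smallskip
\emph{Step 3: the action is almost conserved.} The function
$$
w(t,t')=\la\zeta(t'),\beta(t)\ra=-\la\zeta(t),\beta(t')\ra
$$
has Lipschitz constant $C\ve^{-2}$ in each variable and vanishes on the diagonal. We
define the action
$$
\NN(t)=\int_{-a}^a\frac{g(s)}s\,w(t,t+s)\,ds .
$$
Let $\NN_\mu$ be the same integral over $\mu<|s|<a$, so that
$|\NN-\NN_\mu|\le C\ve^{-2}\mu$. By the equation and the symmetry of $A$, almost
everywhere
$$
\ve^2\frac d{dt}\,w(t,t+s)=\la\beta(t+s),(A^t(s)-A(t))\beta(t)\ra+O(\mu).
$$
The function $f(s)=s^{-1}(A^t(s)-A(t))\beta(t)$ is holomorphic and bounded by $C$ on
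$|s|\le2a$. So \eqref{low} gives $|\dot\NN_\mu|\le C\ve^{-2}\mu|\log\mu|$. By
\eqref{short}, $\|\zeta\|\le C\ve^{-2}\mu$ on $[0,2a]$, and hence
$|\NN_\mu(a)|\le C\ve^{-2}\mu|\log\mu|$. We conclude that
\be\label{upper}
\NN(t)\le C\ve^{-2}(1+T)\,\mu^{1/2}.
\ee

\smallskip
\emph{Step 4: the action controls $\zeta$.} Fix $t$, and set
$\Delta(s)=\zeta(t+s)-\zeta(t)$ and $q(s)=\la B(t+s)\Delta(s),\Delta(s)\ra$. Since
$\la\beta(t+s),\Delta(s)\ra=w(t,t+s)$, identity \eqref{Bzeta} yields
$$
w(t,t+s)=\frac{\ve^2}2\big(q'(s)-\la\dot B\Delta,\Delta\ra\big)-\la BF,\Delta\ra .
$$
We multiply by $g/s$ and integrate. As $0\le q\le C\ve^{-4}s^2$ and $g'/s\le0$, an
integration by parts gives $\int gq'/s\ge\int gq/s^2$. Also
$|s|\,|\la\dot B\Delta,\Delta\ra|\le aC_0^4q\le q/2$ and $\|\Delta\|\le C\ve^{-2}|s|$.
Therefore
\be\label{lower}
\NN(t)+C\ve^{-2}\mu\ \ge\ \frac{\ve^2}4\int_{-a}^a\frac{g\,q}{s^2}\,ds
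\ \ge\ \frac1C\int_0^\ve\|\Delta(s)\|^2ds .
\ee
Let $\zeta_\infty=\sup_{[0,T]}\|\zeta\|$. By \eqref{Bzeta} and one more integration by
parts,
$$
\Big\|\int_0^\ve\zeta(t+s)\,ds\Big\|
=\Big\|\Sigma\int_0^\ve(\ve^2B\dot\zeta-BF)(t+s)\,ds\Big\|
\le C\ve^2\zeta_\infty+C\ve\mu .
$$
Writing $\zeta(t)=\zeta(t+s)-\Delta(s)$, averaging over $s\in[0,\ve]$, and using
\eqref{upper} and \eqref{lower}, we find
$$
\|\zeta(t)\|^2\le C\ve^2\zeta_\infty^2+C\ve^{-3}(1+T)\mu^{1/2}\qquad\text{on }[a,T-a].
$$
Estimate \eqref{short} covers the two end intervals, and the term
$C\ve^2\zeta_\infty^2$ is absorbed.
\end{proof}

\section{A priori bounds and proof of the theorems}

\subsection{Choice of the centers}
Set $p(t,\xi)=Y(\xi)^*\Sigma\beta(t,\xi)\in\R^{2N}$. This is a continuous function, so
Peano's theorem gives a $C^1$ solution of
\be\label{ode}
\dot\xi=V(\xi)+v,\qquad v=\ve^{-1}\mathsf S^{-1}p(t,\xi),\qquad \xi(0)=\xi^0 .
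\ee
Let $\fr_j(y;\xi)=|\Phi_j^{-1}(y)|$ be the label of the curve through $y$, and let
$\fa_j=\fr_j^2/2$. From $|h_j|_{3/2}\le C\ve^2$ and its analogue for $\nn_\xi h_j$ we get
\be\label{label}
|\fr_j-\rho|\le C\ve^2\rho,\qquad |\nn\fr_j|+|\nn_\xi\fr_j|\le C,\qquad
|\rho^{-1}\nn\fa_j|_{1/2}\le C .
\ee
The strong norm of the remainder is measured by
$$
\PP(t)=\sum_j\int W_j'\,\fa_j\,dy
=\sum_j\iint|\chi_{j,r}|\,\Big|\fa_j-\frac{r^2}2\Big|\,dy\,d\nu_j(r).
$$
The second equality holds because $\chi_{j,r}$ has integral zero and the same sign as
$\fa_j-r^2/2$. On each ray, $|\fa_j-r^2/2|\ge\frac12|\rho^2/2-\II_j(r,\theta)|$. The
integral of $|I-I_0|\,dI$ over a set of length $b$ is at least $b^2/4$. Hence
$\|b\|^2\le8\PP$.

We put $m=\delta^{1/2}$ and consider any interval $[0,T]$, $T\le\delta^{-\sigma}$, on which
\be\label{boot}
\xi(t)\in\Xi_1,\qquad D_{j,1}\subset\bar B_{3/2},\qquad \PP\le m^2 .
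\ee
Our aim is to improve the last two conditions. We write
$$
f\prec m^k\qquad\text{if}\qquad f\le C(\ve^{-1}+T)^C\,m^{k+\eta}\quad\text{on }[0,T],
$$
for some $C,\eta>0$ independent of $\sigma,\ve,\delta,T$. Since
$\ve^{-1}+T\le2m^{-2\sigma}$, such a bound implies $f\le m^{k+\eta/2}$ once $\sigma$ and
$\ve_0$ are small enough. This will be used finitely many times, and that is how $\sigma$
is fixed. We also require $c\le\min(c_0,c_1)$.

Let $\bar b_j(\theta)=\int b_j\,d\nu_j$, so that $\int|W_j'|\rho\,d\rho\le\bar b_j$. From
\eqref{boot} and \eqref{ode},
\be\label{crude}
\|\beta\|+\|b\|+\|\bar b_j\|_{L^2}+\|W_j'\|_{L^1}+\ve|v|\le Cm .
\ee
Since $|W_j'|\le M$, we have
$|\nn\Gamma*W_j'|\le C\|W_j'\|_{L^1}^{1/2}$. Together with \eqref{ext}, this gives
\be\label{vel}
|\nn\tilde\psi_j|\le Cm^{1/2}\qquad\text{in }B_3 .
\ee

\subsection{Particle trajectories}
The material derivative of a function of $(y,\xi)$ is
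$\mathsf D=\pp_{V+v}+\ve^{-2}\nn^\perp\Psi_j\cdot\nn$. Let
$\bar{\mathsf D}=\pp_V+\ve^{-2}\nn^\perp\bar\Psi_j\cdot\nn$. Applying $\bar{\mathsf D}$
to the identity $\rho^2/2=\II_j(\fr_j,\theta;\xi)$, we find
$$
\ve^2\,\pp_r\II_j\;\bar{\mathsf D}\fr_j
=\pp_\theta(\bar\Psi_j\circ\Phi_j)-\ve^2\pp_V\II_j=-\pp_\theta R_j .
$$
As $\pp_r\II_j\ge r/2$, it follows that on $\{0<\fr_j\le2\}$
\be\label{Dr}
\mathsf D\fr_j=\ve^{-2}\nn^\perp\psi_j'\cdot\nn\fr_j+O\big(\ve^{-2}(\delta+|v|)\big).
\ee
The right side is $O(\ve^{-2}m^{1/2})$. Along a trajectory $\fr_j$ is Lipschitz in time.
So, if $\fr_j\le\frac32$ at some time in $[0,T]$, then
\be\label{osc}
\operatorname*{osc}_{[0,T]}\,\fr_j\le\gamma:=C\ve^{-2}(1+T)\,m^{1/2}.
\ee
In particular $D_{j,1}\subset B_{5/4}$, and $|\fr_j-r|\le\gamma$ wherever $\chi_{j,r}\ne0$.

\subsection{The nonlinear terms}
The innermost curves have to be treated separately. Let $r_0=m^{4/(8+\alpha)}$. This
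choice ensures that
\be\label{r0}
\gamma/r_0\prec1,\qquad r_0^{2+\alpha/2}\prec m .
\ee
For $r<r_0$, both $D_{j,r}$ and $\bar D_{j,r}$ lie in $B_{2r_0}$, so that $b_j\le2r_0^2$.
For $r\ge r_0$, a point $\rho e^{i\theta}$ where $\chi_{j,r}\ne0$ satisfies
\be\label{close}
\rho\ge r_0/2,\qquad \big|\rho-|\Phi_j(re^{i\theta})|\big|\le C\gamma .
\ee

\begin{lemma}\label{nonlin}
Uniformly over functions $f$ on $\bar B_{3/2}\setminus\{0\}$ with $|f|_{1/2}\le1$,
\be\label{replace}
\Big\|\int_0^\infty\chi_{j,r}\,f\,\rho\,d\rho-(f\circ\Phi_j)\beta_j\Big\|\prec m .
\ee
Moreover $\|F^1\|\prec m$.
\end{lemma}

\begin{proof}
By \eqref{close}, the function in \eqref{replace} is bounded by
$C(\gamma/r_0)^{1/2}b_j$ for $r\ge r_0$. It is bounded by $4r_0^2$ for $r<r_0$. By
\eqref{nu}, its norm is at most $C(\gamma/r_0)^{1/2}m+Cr_0^{2+\alpha/2}$, and
\eqref{r0} gives \eqref{replace}.

The terms $R_j$ and $\psi_j^e$ in $F^1$ are $O(\delta)=O(m^2)$. We estimate those in
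\eqref{terms}. By Proposition \ref{prop}(b), $|\Theta_j|_{1/2}\le C$, so
$\|\mathcal T_1\|\prec m$ by \eqref{replace}. By \eqref{vel},
$|\mathcal T_2|\le Cm^{1/2}b_j/r_0$ for $r\ge r_0$, and
$|\mathcal T_2|\le Cm^{1/2}r_0$ for $r<r_0$. Hence
$$
\|\mathcal T_2\|\le C\,\frac{m^{1/2}}{r_0}\,\big(m+r_0^{2+\alpha/2}\big)\prec m .
$$
In $\mathcal T_3$, the smooth part of $\Gamma_{ji}(y,\cdot)$ is handled by
\eqref{replace}, uniformly in $y$. What remains is $\kappa_j$ times
$$
\iiint\chi_{j,s}(\rho'e^{i\theta'})
\big[\Gamma(y-\rho'e^{i\theta'})-\Gamma(y-\Phi_j(se^{i\theta'}))\big]\,
\rho'd\rho'\,d\theta'\,d\nu_j(s),\qquad y=\Phi_j(re^{i\theta}).
$$
We use the elementary inequality
\be\label{angle}
|\rho e^{i\theta}-\rho'e^{i\theta'}|\ge\pi^{-1}\max(\rho,\rho')\,|\theta-\theta'| .
\ee
For $s\ge r_0$, \eqref{close} and \eqref{angle} bound the bracket by
$$
\log\Big(1+\frac{C\gamma}{r_0|\theta-\theta'|}\Big)
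\le C\Big(\frac\gamma{r_0}\Big)^{1/2}|\theta-\theta'|^{-1/2}.
$$
By Young's inequality and \eqref{crude}, this range contributes at most
$C(\gamma/r_0)^{1/2}m$ to the norm. For $s<r_0$ we bound the two terms in the bracket
separately, using
$$
\int_{B_{2r_0}}|\Gamma(y-y')|\,dy'\le Cr_0^2|\log r_0|,\qquad
\int_0^{2\pi}|\Gamma(y-\Phi_j(se^{i\theta'}))|\,d\theta'\le C|\log s| .
$$
By \eqref{nu}, this range contributes at most $Cr_0^{2+\alpha}|\log r_0|\prec m$.
\end{proof}

\subsection{The weak norm}

\begin{lemma}\label{weak}
We have $|v|+\|\Sigma\beta\|\prec m$. Moreover, uniformly over $f$ with $|f|_{1/2}\le1$,
\be\label{test}
\Big|\int W_j'\,f\,dy\Big|\prec m .
\ee
\end{lemma}

\begin{proof}
We differentiate $p=Y^*\Sigma\beta$ along $\xi(t)$ and use \eqref{eqbeta}. By
\eqref{eqY},
$$
Y^*A\beta+\ve^2(\pp_VY)^*\Sigma\beta=-\mathsf M^Tp+O(\delta).
$$
By \eqref{ode}, $\ve Y^*\Sigma Zv=p+O(\ve^2|p|)$. The terms $Y^*F^2$ and
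$\ve^2(\pp_vY)^*\Sigma\beta$ are $O(\ve^2|p|)$ as well. Thus
$$
\ve^2\dot p=-p+O(\ve^2|p|)+O(\|F^1\|+\delta),\qquad p(0)=0 .
$$
Lemma \ref{nonlin} gives $|p|\prec m$, and hence $|v|\prec m$.

Since $(\Sigma Y)^*\beta=-p$, equation \eqref{eqbeta} can now be written as
$$
\ve^2\pp_t\Sigma\beta=\tilde A(\xi(t))\beta+F,\qquad
F=F^1+F^2-\ve\Sigma Zv+\Sigma Yp,\qquad \|F\|\prec m .
$$
For each $t$, let $\xi^t(s)$ solve $d\xi^t/ds=V(\xi^t)$ in complex time, with
$\xi^t(0)=\xi(t)$. It is defined on a disc of fixed radius. For real $s$, Gronwall's
inequality gives $|\xi^t(s)-\xi(t+s)|\le C\sup|v|$. By Lemma \ref{slow}, we can apply
Lemma \ref{adia} to $\beta/(Cm)$, with $A^t(s)=\tilde A(\xi^t(s))$ and $\mu=m^\eta$ for
some fixed $\eta\in(0,1)$. Note that $\mu\ge\delta\ge e^{-c_1/\ve^2}$. The result is
$$
\|\Sigma\beta\|\le C\ve^{-2}(1+T)^{1/2}m^{1+\eta/4}\prec m .
$$

To prove \eqref{test}, by \eqref{replace} it suffices to bound
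$\la\beta_j,f\circ\Phi_j\ra$. We mollify $f\circ\Phi_j$ in $\theta$ at scale $\tau$ and
integrate by parts in the mollified term. This gives the bound
$C\tau^{1/2}m+C\tau^{-1/2}\|\Sigma\beta\|$. We conclude by taking for $\tau$ a small
power of $m$.
\end{proof}

\subsection{The strong norm}

\begin{lemma}\label{strong}
We have $\PP\prec m^2$.
\end{lemma}

\begin{proof}
The function $\bar W_j+W_j'$ is transported by the flow, and $\int\bar W_j\fa_j\,dy$ does
not depend on $\xi$. Since $\fa_j-r^2/2$ vanishes on $\pp\bar D_{j,r}$ and the velocity
is divergence free,
$$
\int_{\bar D_{j,r}}\mathsf D\fa_j\,dy
=\frac d{dt}\int_{\bar D_{j,r}}\Big(\fa_j-\frac{r^2}2\Big)dy=0 .
$$
Hence $\dot\PP=\sum_j\int W_j'\,\mathsf D\fa_j\,dy$. By \eqref{Dr} and \eqref{crude},
$$
\dot\PP=\ve^{-2}\sum_j\int W_j'\,\nn^\perp\psi_j'\cdot\nn\fa_j\,dy
+O\big(\ve^{-2}m(\delta+|v|)\big).
$$
The last term is $\prec m^2$ by Lemma \ref{weak}. The contribution of the smooth part of
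$\Gamma_{ji}$ to $\nn\psi_j'$ is $\prec m$ by \eqref{test}, so its contribution to
$\dot\PP$ is $\prec m^2$. By symmetrization, the singular part of the integral is
$\kappa_j$ times
$$
\iint k(y,y')W_j'(y)W_j'(y')\,dy\,dy',\qquad
k=\tfrac12\nn^\perp\Gamma(y-y')\cdot\big(\nn\fa_j(y)-\nn\fa_j(y')\big).
$$
Let $\rho_>=\max(\rho,\rho')$. By \eqref{label},
$|\nn\fa_j(y)-\nn\fa_j(y')|\le C|y-y'|^{1/2}\rho_>^{1/2}$. Then \eqref{angle} gives
$|k|\le C|\theta-\theta'|^{-1/2}$.

Let $\vartheta(\theta-\theta')$ be a cut-off, with Lipschitz constant $1/\tau$, equal to
$0$ for $|\theta-\theta'|\le\tau$ and to $1$ for $|\theta-\theta'|\ge2\tau$. By Young's
inequality, the kernel $(1-\vartheta)k$ contributes at most
$$
C\iint_{|\theta-\theta'|\le2\tau}
\frac{\bar b_j(\theta)\,\bar b_j(\theta')}{|\theta-\theta'|^{1/2}}\,d\theta\,d\theta'
\le C\tau^{1/2}m^2 .
$$
Now fix $y'$. By \eqref{angle}, the function $\vartheta\rho_>\nn^\perp\Gamma(y-y')$ has
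Lipschitz norm at most $C\tau^{-2}$ in $(\log\rho,\theta)$. By \eqref{label},
$|\rho_>^{-1}(\nn\fa_j-\nn\fa_j(y'))|_{1/2}\le C$. Thus
$|\vartheta k(\cdot,y')|_{1/2}\le C\tau^{-2}$. By \eqref{test} and \eqref{crude}, the
kernel $\vartheta k$ contributes at most $C\tau^{-2}m^{2+\eta}$, for a fixed $\eta>0$.
Taking $\tau=m^{\eta/4}$, we get $|\dot\PP|\prec m^2$. Since $\PP(0)=0$, the lemma follows.
\end{proof}

\subsection{Conclusion of the proof of Theorem \ref{teo2}}
The family $\omega_*$ and the field $V$ are those of Proposition \ref{prop}. On any
interval where \eqref{boot} holds, we have shown that $D_{j,1}\subset B_{5/4}$ and
$\PP\le m^2/2$, and also that $|\dot\xi|\le C$. These conditions hold at $t=0$, and the
quantities involved are continuous in time. Hence the solution of \eqref{ode} can be
continued, with \eqref{boot} in force, until $t=\delta^{-\sigma}$ or until it reaches
$\pp\Xi_1$.

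Part (i) follows from \eqref{crude}, Lemma \ref{weak} and
$\|\omega-\hat\omega\|_{L^1}\le\delta$. Part (iii) follows from \eqref{osc} and
\eqref{label}, because $\gamma\le\ve^2$ when $\sigma$ is small. For (ii), we use
\eqref{ext} and the bound $|\nn\hat\Psi|\le C\ve^{-1}$ to get
$$
\Big|\frac d{dt}\EE(\hat\omega)\Big|
=\Big|\int\hat\omega\,\nn^\perp\Psi^e\cdot\nn\hat\Psi\Big|\le C\ve^{-1}\delta .
$$
Each $W_j'$ has integral zero, so
$|\EE(\hat\omega)-\EE(\omega_*)|\le C\sum_j\|W_j'\|_{L^1}\le Cm$. It follows that
$\EE(\omega_*(\cdot;\xi(t)))$ varies by at most $Cm\le C\ve^4$ on $[0,T]$. Proposition
\ref{prop}(c) now gives (ii). \qed

\subsection{Proof of Theorem \ref{teo1} and Corollary \ref{coro}}
Take $\delta=e^{-c/\ve^2}$ in Theorem \ref{teo2}, so that
$\delta^{-\sigma}=e^{c\sigma/\ve^2}$. When the profiles are Lipschitz,
$\bar W_j=U_j(\fr_j)$, and \eqref{label} gives $|\omega_*-\omega_0|\le C$ and
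$|\nn\omega_*|\le C\ve^{-3}$. Let $\omega(\cdot,0)$ be a mollification of
$\omega_*(\cdot;\xi^0)$ at scale $\ve^4\delta$. This datum is smooth and satisfies the
hypothesis of Theorem \ref{teo2}. It is supported in $\bigcup_jB_{5\ve/4}(\xi_j^0)$, with
mass $\kappa_j$ in the $j$-th ball, and $|\omega(\cdot,0)-\omega_0(\cdot;\xi^0)|\le C$.

Parts (i) and (ii) give \eqref{est2}. Part (iii) gives the statement on the support. It
also shows that
$$
|\omega_0(\mathsf X_t(x);\xi(t))-\omega_0(x;\xi^0)|\le C\qquad\text{for all }x\in\Omega,
$$
because $\omega_0$ is radial about each center and has Lipschitz constant $C\ve^{-3}$.
Since $\omega$ is constant along trajectories, $|\phi|\le C$. This is the first bound in
\eqref{est1}.

Let $\phi_j$ be the part of $\phi$ supported in $B_{2\ve}(\xi_j)$. It has integral zero.
By \eqref{green}, its stream function has gradient at most $C\ve$ everywhere. Outside
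$B_{4\ve}(\xi_j)$ that stream function equals
$\int(G(x,x')-G(x,\xi_j))\phi_j(x')\,dx'=O(\ve^2)$, and the gradient bound extends this
estimate to the inside. This proves \eqref{est1} and Theorem \ref{teo1}.

In case (b) of Corollary \ref{coro}, choose $d$ so that the compact component lies in the
interior of $\Xi_d$. By \eqref{est2}, $\xi(t)$ cannot leave it when $\ve$ is small. For
$N=1$ and $\Omega$ bounded the hypothesis holds, because $H(x,x)\to+\infty$ at
$\pp\Omega$. In case (a), conservation of $\int|x|^2\omega$ bounds all the $|\xi_j(t)|$
from above. The inequality
$$
-\frac1{4\pi}\sum_{i\ne j}\kappa_i\kappa_j\log|\xi_i-\xi_j|=K(\xi(t))\le K(\xi^0)+1
$$
then bounds the mutual distances from below by some $d_0>0$ independent of $d$. It
suffices to take $d<d_0$. \qed

\end{document}
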